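# Identifying rectifiable measures in arbitrary metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Badger and Schul identified the 1-rectifiable part of a Radon measure on $\mathbb R^n$ by a pointwise test. We solve this problem in every complete separable metric space, without doubling, connectivity or absolute continuity assumptions. We also extend their square-function test to arbitrary measures on Hilbert space and show that their range of exponents is sharp. Finally, for every $m$, we prove a sharp integral condition for $m$-rectifiability, which is necessary and sufficient on uniformly disconnected sets.

## 1. Introduction

Throughout, $X$ is a complete separable metric space and $\mu$ is a Borel measure that is finite on bounded sets. Balls $B(x,r)$ are open, $r_k=2^{-k}$, and $0/0=0$, $1/0=\infty$, $1/\infty=0$. A set is *$r$-separated* if distinct points are at distance at least $r$.

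An *$m$-piece* is a Lipschitz image in $X$ of a compact subset of $\mathbb R^m$. There is a unique decomposition $\mu=\mu^m_{\rm rect}+\mu^m_{\rm pu}$ in which the first part is *$m$-rectifiable* (carried by countably many $m$-pieces) and the second vanishes on every $m$-piece. In a geodesic space, such as a Banach space or a Carnot group, the 1-pieces are exactly the compact subsets of rectifiable curves.

### Previous results

Badger and Schul [BS2, Theorem A] proved that, for $X=\mathbb R^n$ and $1\le p\le2$,
$$\mu^1_{\rm rect}=\mu\llcorner\{x:\underline D^1(\mu,x)>0,\ J_p^*(\mu,x)<\infty\}.$$
Here $\underline D^1(\mu,x)=\liminf_{r\to0}\mu(B(x,r))/2r$, and $J_p^*$ is a density-normalized Jones square function. The best results I know in other spaces, without assuming $\mu\ll\mathcal H^1$, cover:

- arbitrary measures on Carnot groups (Badger–Li–Zimmerman [BLZ]);
- pointwise doubling measures on Hilbert space (Naples [Na]);
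- doubling measures with connected support on metric spaces (Azzam–Mourgoglou [AM]).

The first two rely on a two-sided analyst's traveling salesman theorem, which is unavailable in general Banach or metric spaces.

For $m\ge2$, the identification problem is open even in $\mathbb R^n$ [Ba]. A theorem of Balka and Keleti [BK] implies that the part of $\mu$ with upper local dimension strictly less than $m$ is $m$-rectifiable [Ba, Corollary 1.2]. Square packings [BS3] give examples of dimension exactly $m$ [Ba].

### New results

For $c,s>0$, put
$$H_c(s)=\{y\in X:\mu(B(y,s))>cs\},\qquad E_c=\{x\in X:\mu(B(x,s))\ge2cs\ \text{ for all }0<s\le1\}.$$
The sets $E_c$ are closed, their bounded subsets are totally bounded, and $\bigcup_cE_c=\{\underline D^1>0\}$.

A *heavy $s$-chain* is a finite sequence in $H_c(s)$ with consecutive distances less than $2s$. The *cluster* $C_c(x,s)$ is the union of the balls $B(y,s)$ over all endpoints $y$ of heavy $s$-chains starting at $x$. It is empty if $x\notin H_c(s)$. Define
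$$I_c(x)=\int_0^1\frac{ds}{\mu(C_c(x,s))}.$$
The set $\{(x,s,z):z\in C_c(x,s)\}$ is open, so $I_c$ is Borel.

**Theorem A.** *For every $X$ and $\mu$,*
$$\mu^1_{\rm rect}=\mu\llcorner\{x:I_c(x)<\infty\text{ for some }c>0\}.$$

There is also a test of the same form as that of Badger and Schul, in which each coefficient depends only on the measure in one ball.

A *grid* for $E_c$ consists of families $\mathcal D_k$, $k\ge0$, of disjoint Borel sets ("cubes") covering $E_c$, with centres $z_Q\in E_c$, such that:

- each cube of $\mathcal D_{k+1}$ lies in a cube of $\mathcal D_k$;
- $Q\subset\overline B(z_Q,2r(Q))$, where $r(Q)=r_k$ for $Q\in\mathcal D_k$;
- $\mathcal D_k$ splits into a bounded number, independent of $k$, of subfamilies with $r_k$-separated centres.

Grids always exist (§4). In $\mathbb R^n$ one may use the dyadic cubes that meet $E_c$, after a shift of index.

Fix an integer $q\ge128$. Call $B(z,R)$ *flat* if, with $s=R/q$, there are $y_{-q},\dots,y_q\in H_c(s)$ such that
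$$d(y_0,z)<s,\qquad \big|d(y_i,y_j)-|i-j|s\big|<s,\qquad H_c(s)\cap B(z,R/2)\subset\bigcup_iB(y_i,2s).$$
Thus the heavy points near $z$ resemble a segment. Let $b(Q)=0$ if $B(z_Q,64r(Q))$ is flat, and $b(Q)=1$ otherwise.

**Theorem B.** *For every $X$, $\mu$, $c>0$ and grid,*
$$\mu^1_{\rm rect}\llcorner E_c=\mu\llcorner\Big\{x\in E_c:\sum_{Q\ni x}b(Q)\frac{r(Q)}{\mu(Q)}<\infty\Big\}.\tag{1}$$

Since $\mu^1_{\rm rect}$ is carried by $\bigcup_jE_{1/j}$, this determines $\mu^1_{\rm rect}$.

In Hilbert space we can use the anisotropic beta numbers of [BS2], with balls in place of tripled cubes. Fix $A\ge4000$. For a ball $B$ of radius $t$ and a line $\ell$, set
$$\beta_p(B,\ell)^p=\frac1{\mu(B)}\int_B\Big(\frac{\operatorname{dist}(y,\ell)}t\Big)^pd\mu(y),\qquad 
\beta_p^*(Q)^2=\inf_\ell\sup_B\ \beta_p(B,\ell)^2\min\Big\{\frac{\mu(B)}t,1\Big\}.$$
The supremum is over balls $B\subset B(z_Q,Ar(Q))$ of radius $t\in\{r(Q),2r(Q)\}$.

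**Theorem C.** *If $X$ is a real Hilbert space and $1\le p\le2$, then (1) holds for every $\mu$, $c$ and grid with $b(Q)$ replaced by $\beta_p^*(Q)^2$.*

This needs neither the finite dimension of [BS2] nor the doubling hypothesis of [Na]. Example 7 shows that [BS2, Theorem A] fails for every $p>2$, answering a question in that paper.

Finally, let
$$M_m(x)=\int_0^1\frac{dr}{\mu(B(x,r))^{1/m}}.$$
A set $U$ is *uniformly disconnected* if there is $\lambda\ge1$ such that, for all $r>0$, every finite sequence in $U$ with steps less than $r$ has diameter at most $\lambda r$. Ultrametric spaces are examples.

**Theorem D.** *For every $X$, $\mu$ and integer $m\ge1$, the measure $\mu\llcorner\{M_m<\infty\}$ is $m$-rectifiable. If $U$ is a uniformly disconnected Borel set, then*
$$\mu^m_{\rm rect}\llcorner U=\mu\llcorner\{x\in U:M_m(x)<\infty\}.$$

Upper local dimension less than $m$ implies $M_m<\infty$, so this contains [Ba, Corollary 1.2]. It also reaches the critical dimension: the bound $\mu(B(x,r))\gtrsim r^m\log^a(1/r)$ suffices for $a>m$, but not for $a=m$. The general identification problem for $m\ge2$ is not solved here. For $m=1$ and $X=\mathbb R^n$, a dyadic form of the first assertion is in [BS1].

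The proofs of Theorems A, B and D use only textbook results. Theorem C uses two known theorems, stated in §5.

## 2. Four lemmas

The *$r$-components* of a compact set $F$ are the classes of points that can be joined within $F$ by steps of length less than $r$. There are finitely many, they are compact, and their mutual distances are at least $r$. Let $n_k(F)$ be the number of $r_k$-components.

**Lemma 1.** *Let $K$ be a nonempty compact subset of a metric space, $\nu$ a Borel measure finite on bounded sets, and $0<a<a'$. Suppose that, for each $k\ge0$, the shell $\{ar_k\le\operatorname{dist}(\cdot,K)\le a'r_k\}$ contains $p_k$ disjoint Borel sets of measure at least $ar_k$. Then $\sum_kp_kr_k<\infty$.*

*Proof.* The shells lie in one bounded set and have bounded overlap. ∎

**Lemma 2.** *Let $\mathcal P_k$, $k\ge0$, be finite families of disjoint bounded Borel sets, each meeting a set $F$. Suppose each member of $\mathcal P_{k+1}$ lies in a member of $\mathcal P_k$. Regard sets at different levels as distinct, and let $a(P)\ge0$. If*
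$$g=\sum_P\frac{a(P)}{\mu(P)}1_P\le N\quad\text{on }F,$$
*then $\sum_Pa(P)\le N\mu(\bigcup\mathcal P_0)$.*

*Proof.* The hypothesis forces $a(P)=0$ when $\mu(P)=0$. Let $g_j$ be the sum over levels at most $j$. Given $y\in\bigcup\mathcal P_0$, choose $x\in F$ in the deepest set of level at most $j$ that contains $y$. Then $g_j(y)\le g(x)\le N$. Integrate in $y$ and let $j\to\infty$. ∎

The next lemma uses the classical relation between chain components and minimal spanning trees; see [INT].

**Lemma 3.** *If $F\subset E_c$ is compact and $\sum_kr_k\,(n_{k+1}(F)-n_k(F))<\infty$, then $F$ is a 1-piece.*

*Proof.* Let $Y\subset F$ be finite. For large $j$, extend $Y$ to a maximal $r_j$-separated set $V\subset F$. The balls $B(v,r_j/2)$, $v\in V$, are disjoint, so
$$r_j\,\#V\le c^{-1}\mu(\{\operatorname{dist}(\cdot,F)<1\}).\tag{2}$$

Every point of $F$ is at distance less than $r_j$ from a point of $V$, necessarily in the same $r_j$-component. Hence the points of $V$ in each $r_j$-component can be joined by a tree with edges shorter than $3r_j$. Successively for $k=j-1,\dots,0$, add $n_{k+1}-n_k$ edges of length at most $r_k+2r_j\le2r_k$, so that the points of $V$ in each $r_k$-component become connected. Finish with $n_0-1$ edges of length at most $\operatorname{diam}F$. By (2) and the hypothesis, the resulting tree has length at most a constant $L$ independent of $Y$.

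Walking around the tree gives a map $t:Y\to[0,2L]$ with $|t(x)-t(x')|\ge d(x,x')$. By compactness of $[0,2L]^F$, such a map exists on all of $F$. Its inverse is 1-Lipschitz and extends to $\overline{t(F)}$. ∎

Fix $0<\eta\le1/16$. An $r_k$-component $P$ of $F$ *leaks* if, for some $s\in[\eta r_k/2,\eta r_k]$, a heavy $s$-chain runs from $P$ to a point at distance at least $r_k/4$ from $P$.

**Lemma 4.** *For compact $F$, we have $\sum_kr_k\,\#\{\text{leaking }r_k\text{-components}\}<\infty$.*

*Proof.* Let $y$ be the first point of such a chain with $\operatorname{dist}(y,P)\ge r_k/4$. On $B(y,s)$ we have $3r_k/16\le\operatorname{dist}(\cdot,P)\le7r_k/16$. So $P$ is the unique nearest component to every point of this ball. Consequently, the balls obtained from different $r_k$-components are disjoint and lie in a shell about $F$. Each has measure at least $c\eta r_k/2$. Apply Lemma 1. ∎

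## 3. Proof of Theorem A

The first assertion below is known; compare [BLZ, §2].

**Proposition 5.** *Let $K$ be an $m$-piece, and let $P_k(x)$ be the $r_k$-component of $K$ containing $x$. For $\mu$-a.e. $x\in K$,*
$$\liminf_{r\to0}\frac{\mu(B(x,r))}{r^m}>0\qquad\text{and}\qquad\sum_{k\ge0}\frac{r_k}{\mu(P_k(x))^{1/m}}<\infty.$$

*Proof.* After dilating the domain, write $K=f(S)$ with $S\subset\mathbb R^m$ compact and $f$ 1-Lipschitz.

Let $Z\subset K$ be the set where the lower limit is zero, and let $\varepsilon>0$. The $5r$-covering lemma gives disjoint balls $B(x_i,\rho_i)$, with $x_i\in Z$ and $\rho_i\le1$, whose fivefold enlargements cover $Z$ and have measure at most $\varepsilon\rho_i^m$. The Euclidean balls of radii $\rho_i/2$ about chosen preimages of the $x_i$ are disjoint. Thus $\mu(Z)\le C(S)\varepsilon$, and so $\mu(Z)=0$.

For an $r_k$-component $P$, let $U_P\subset\mathbb R^m$ be the open $r_k/2$-neighbourhood of $f^{-1}(P)$. These sets are disjoint at each level. If $P'$ ranges over the $r_{k+1}$-components in $P$, then $U_P=(\bigcup U_{P'})+B(0,r_k/4)$. The Brunn–Minkowski inequality gives
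$$|U_P|^{1/m}\ge\Big(\sum_{P'}|U_{P'}|\Big)^{1/m}+\kappa r_k,\qquad\kappa=\kappa(m)>0.$$
Multiply by $\mu(P)^{1-1/m}$, read as $1$ if $m=1$. By Hölder's inequality,
$$\mu(P)^{1-1/m}|U_P|^{1/m}\ge\sum_{P'}\mu(P')^{1-1/m}|U_{P'}|^{1/m}+\kappa r_k\,\mu(P)^{1-1/m}.$$
Sum over $P$ and telescope in $k$ to get $\sum_kr_k\sum_P\mu(P)^{1-1/m}<\infty$. Hence the series in the statement is integrable over $K$. ∎

By inner regularity, a Borel function $J:E_c\to[0,\infty]$ satisfies $\mu^1_{\rm rect}\llcorner E_c=\mu\llcorner\{J<\infty\}$ provided that:

- **(S)** every compact $F\subset E_c$ on which $J$ is bounded is a 1-piece;
- **(N)** $J<\infty$ almost everywhere on every 1-piece $K\subset E_c$.

We check these for $J=I_c$.

**(N).** If $x\in K$, $k\ge1$ and $r_k\le s\le2r_k$, then $P_k(x)\subset C_c(x,s)$. Therefore $I_c(x)\le\sum_kr_k/\mu(P_k(x))$, and Proposition 5 applies.

**(S).** Suppose $I_c\le N$ on $F$, and take $\eta=1/16$. For an $r_k$-component $P$ of $F$, let $P^+$ be its open $r_k/2$-neighbourhood in $X$. These sets form nested disjoint families as in Lemma 2, and $P^+\cap F=P$. If $P$ does not leak, then
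$$C_c(x,s)\subset P^+\qquad(x\in P,\ \ r_k/32\le s\le r_k/16).$$
Put $a(P^+)=r_k/32$ in that case, and $a(P^+)=0$ otherwise. The function $g$ of Lemma 2 then satisfies $g\le I_c\le N$ on $F$. Lemma 2 controls the components that do not leak, and Lemma 4 controls the rest. Thus $\sum_kr_kn_k(F)<\infty$, and Lemma 3 gives (S).

If $I_c(x)<\infty$, then $x\in H_c(s)$ for almost every $s\le1$. Hence $x\in E_{c/2}$ and $I_{c/2}(x)\le I_c(x)$. The set in Theorem A therefore equals $\bigcup_j\{x\in E_{1/j}:I_{1/j}(x)<\infty\}$. By Proposition 5, $\mu^1_{\rm rect}$ is carried by $\bigcup_jE_{1/j}$. This proves Theorem A. ∎

## 4. Proof of Theorem B

### Existence of grids

Choose maximal $r_k$-separated sets $Z_k\subset E_c$. Each has finitely many points in any bounded set. Give every point of $Z_{k+1}$ a parent in $Z_k$ at distance less than $r_k$.

For $z\in Z_k$, let $T_z$ be the set of limits of infinite lines of descent from $z$. It is a compact subset of $\overline B(z,2r_k)$, and it is the union of the sets attached to the children of $z$. By a diagonal argument, the sets $T_z$ of each level cover $E_c$. Make them disjoint from the top down, within each parent cube, and discard empty sets. The result is a grid.

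### Sufficiency

Suppose the sum in (1) is bounded on a compact set $F\subset E_c$. By Lemma 2,
$$\sum_{Q\cap F\ne\emptyset}b(Q)r(Q)<\infty.$$
Let $P$ be an $r_k$-component of $F$ that is not an $r_{k-1}$-component. There are at least $n_k-n_{k-1}$ such components. Choose $x\in P$ and $x'\in F\setminus P$ with $d(x,x')<2r_k$, and let $x\in Q\in\mathcal D_{k+3}$. Since $\operatorname{diam}Q<r_k$, different $P$ give different $Q$.

Both $x$ and $x'$ lie in $E_c\cap B(z_Q,4r_k)$. If $b(Q)=0$, then $B(z_Q,8r_k)$ is flat, so a heavy $(8r_k/q)$-chain joins $x$ to $x'$. In that case $P$ leaks, with $\eta=8/q$. Lemma 4 now gives $\sum_kr_k(n_k-n_{k-1})<\infty$, and Lemma 3 gives (S).

### Cubes along a curve

Let $K\subset E_c$ be a nonempty 1-piece. For any coefficients $a(Q)\ge0$,
$$\int_K\sum_{Q\ni x}\frac{a(Q)}{\mu(Q)}\,d\mu(x)\le\sum_{Q\cap K\ne\emptyset}a(Q).\tag{3}$$
Call a family of cubes *negligible* if $\sum r(Q)<\infty$ over it. We must show that the cubes meeting $K$ with $b(Q)=1$ form a negligible family. This is a bilateral weak geometric lemma in the sense of David and Semmes [DSe]. For doubling curves, compare [DSc].

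Embed $X$ isometrically in a Banach space. Then $K$ lies on a nonconstant Lipschitz curve $\Gamma=\gamma([0,1])$ in that space.

Let $\mathcal H^1_\delta(S)$ be the infimum of $\sum\operatorname{diam}U_i$ over countable covers of $S$ by sets of diameter at most $\delta$. It is additive on sets at distance greater than $\delta$. Projecting by a distance function shows that $\mathcal H^1_\delta(S)\ge\operatorname{diam}S$ for connected $S$, and that
$$\mathcal H^1_\delta(\Gamma\cap B(w,t))\ge t\qquad(w\in\Gamma,\ t\le\tfrac12\operatorname{diam}\Gamma).\tag{4}$$
Only finitely many cubes of each level meet $K$. We may therefore discard the first few levels and assume that all radii below are small enough for (4).

Put $h(\delta)=\mathcal H^1_\delta(\Gamma)$. Suppose finitely many sets $S_j\subset\Gamma$ have mutual distances greater than $\delta$, and $\operatorname{diam}S_j+2\delta\le\rho$. Then
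$$\sum_j\big(\mathcal H^1_\delta(S_j)-\operatorname{diam}S_j-2\delta\big)\le h(\delta)-h(\rho).\tag{5}$$
Indeed, in any $\delta$-cover of $\Gamma$, we may replace the sets meeting $S_j$ by their union, for each $j$, and obtain a $\rho$-cover.

Also, for every bounded nonincreasing function $\phi$ on $(0,\infty)$ and $0<a<a'$, telescoping gives
$$\sum_k\big(\phi(ar_k)-\phi(a'r_k)\big)<\infty.\tag{6}$$

The next lemma replaces the doubling hypothesis.

**Lemma 6.** *Let $0<\varepsilon\le1/100$ and $\Lambda\ge1$. After a negligible family is discarded, each cube $Q$ meeting $K$ has a point $w_Q\in K$ with $d(w_Q,z_Q)<\varepsilon r(Q)$. Moreover, the remaining cubes of level $k$ split into a bounded number of classes, independent of $k$, in each of which the $w_Q$ are $\Lambda r_k$-separated.*

*Proof.* We may work with one subfamily of each $\mathcal D_k$ whose centres are $r_k$-separated. Write $r=r_k$ and $\delta=\varepsilon r$. A cube meeting $K$ has $\operatorname{dist}(z_Q,K)\le2r$. Those with $\operatorname{dist}(z_Q,K)\ge\delta$ are negligible, by Lemma 1 applied to the balls $B(z_Q,\delta/2)$. Choose $w_Q$ for the others. At level $k$ these points form an $(r-2\delta)$-separated set $W$.

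Call $w\in W$ *crowded* if $\#(W\cap B(w,\Lambda r))>40\Lambda$. Take a maximal $2\Lambda r$-separated set $\{a_j\}$ of crowded points. Assign each point of $W\cap\bigcup_jB(a_j,2\Lambda r)$ to a nearest $a_j$. The resulting disjoint sets $W_j$ cover the crowded points, and $\#W_j>40\Lambda$.

Let $S_j=\Gamma\cap\bigcup_{w\in W_j}B(w,r/4)$. The balls involved have mutual distances greater than $\delta$, so
$$\mathcal H^1_\delta(S_j)\ge\tfrac r4\#W_j,\qquad\operatorname{diam}S_j+2\delta\le5\Lambda r\le\tfrac r8\#W_j.$$
By (5), $\frac r8\#\{\text{crowded points}\}\le h(\varepsilon r)-h(5\Lambda r)$. By (6), the crowded cubes are negligible. Greedy colouring splits the rest into at most $40\Lambda$ classes as required. ∎

### Necessity

At level $k$, write $R=64r_k$, $s=R/q$ and $\delta=s/100$. Apply Lemma 6 with $\varepsilon=\delta/r_k$ and $\Lambda=640$. It suffices to treat one class at each level, so the points $w=w_Q$ of level $k$ are $10R$-separated.

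Discard the at most two cubes per level for which $\overline B(w,R)$ contains $\gamma(0)$ or $\gamma(1)$. For each remaining cube, choose an arc $\alpha=\gamma([t_-,t_+])\subset\overline B(w,R)$ that contains $w$ and whose endpoints $p_\pm=\gamma(t_\pm)$ are at distance $R$ from $w$.

We claim that the following hold outside a negligible family.

**(a)** For $t_-\le u\le v\le t_+$,
$$d(p_-,\gamma(u))+d(\gamma(u),\gamma(v))+d(\gamma(v),p_+)\le d(p_-,p_+)+9\delta.$$

**(b)** Every point of $\Gamma\cap B(w,3R/4)$ is at distance less than $15\delta$ from $\alpha$.

**(c)** Every point of $\alpha$ is at distance less than $\delta$ from $K$.

**(d)** Every point of $H_c(s)\cap B(z_Q,R/2)$ is at distance less than $s+\delta$ from $K$.

*Proof of (a).* Let $\tau(\rho)$ be the infimum of the lengths of curves $\sigma$ with $\|\sigma-\gamma\|_\infty\le\rho$. This function is bounded and nonincreasing. Take a rectifiable $\sigma$ with $\|\sigma-\gamma\|_\infty\le\delta$. If (a) fails, its length on $[t_-,t_+]$ exceeds
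$$d(p_-,p_+)+3\delta\ge\|\sigma(t_-)-\sigma(t_+)\|+\delta.$$
The intervals $[t_-,t_+]$ of one level are disjoint. Replacing $\sigma$ by its chord on each interval where (a) fails gives a curve within $3R$ of $\gamma$. Hence $\delta\,\#\{\text{failures}\}\le\tau(\delta)-\tau(3R)$, and (6) applies.

*Proof of (b).* Assume (a). Taking $\gamma(u)=\gamma(v)=w$ gives $d(p_-,p_+)\ge2R-9\delta$. If (b) fails at $y$, put $S=\alpha\cup(\Gamma\cap B(y,13\delta))$. Its two parts are at distance at least $2\delta$, so $\mathcal H^1_\delta(S)\ge2R+4\delta$. On the other hand, $S\subset\overline B(w,R)$. By (5), $2\delta\,\#\{\text{failures}\}\le h(\delta)-h(3R)$, and (6) applies.

*Proof of (c) and (d).* If (c) fails at $y$, use $B(y,\delta/2)$ and the measure $\mathcal H^1\llcorner\Gamma$ in Lemma 1. If (d) fails at $y$, use $B(y,s)$ and $\mu$. These balls lie in $B(w,2R)$, so they are disjoint at each level. They have measure $\gtrsim r_k$ and distance at least $\delta/2$ from $K$. This proves the claim.

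It remains to deduce flatness from (a)–(d). Let $f(y)=d(p_-,y)-R$. By (a) and the triangle inequality,
$$|f(y)-f(y')|\le d(y,y')\le|f(y)-f(y')|+9\delta\qquad(y,y'\in\alpha).$$
Also $f(w)=0$ and $[-R,R-9\delta]\subset f(\alpha)\subset[-R,R]$. For $|i|\le q$, choose $x_i\in\alpha$ with $|f(x_i)-is|\le9\delta$ and $x_0=w$. By (c), choose $y_i\in K\subset H_c(s)$ with $d(x_i,y_i)<\delta$. Then $d(y_0,z_Q)<2\delta<s$ and
$$\big|d(y_i,y_j)-|i-j|s\big|\le29\delta<s.$$

Let $y\in H_c(s)\cap B(z_Q,R/2)$. By (d) and (b), some $y'\in\alpha$ has $d(y,y')<s+16\delta$. Choose $i$ with $|f(y')-is|\le s/2$. Then $d(y,y_i)<3s/2+35\delta<2s$. Thus $b(Q)=0$. By (3), condition (N) holds, and Theorem B is proved. ∎

## 5. Hilbert space

We use two results in a separable Hilbert space. Put
$$\beta_\Gamma(y,t)=\inf_\ell\ \sup_{z\in\Gamma\cap B(y,t)}\operatorname{dist}(z,\ell)/t.$$

**Schul's theorem** ([Sc, Theorem 1.1], with corrections in [BM]). *Let $\Gamma$ be a rectifiable curve, $Y_k$ nested maximal $r_k$-separated subsets of $\Gamma$, and $A'>1$. Then $\sum_{k\ge0}\sum_{y\in Y_k}\beta_\Gamma(y,A'r_k)^2r_k<\infty$.*

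**Naples' theorem** ([Na, Theorem C], extending [BS2, Proposition 3.6]). *Let $C>1$, and let $V_k$, $k\ge0$, be nonempty finite $r_k$-separated subsets of a ball of radius $C$. Suppose each point of $V_k$ is at distance less than $Cr_k$ from $V_{k+1}$ and, if $k\ge1$, from $V_{k-1}$. Suppose that, for $k\ge1$ and $v\in V_k$, the set $(V_{k-1}\cup V_k)\cap\overline B(v,264Cr_k)$ lies within $\alpha_{k,v}r_k$ of a line. If $\sum_{k,v}\alpha_{k,v}^2r_k<\infty$, then the Hausdorff limit of the $V_k$ lies on a rectifiable curve.*

*Proof of Theorem C.* **(S).** We may assume $\operatorname{diam}F\le1$, since a finite union of 1-pieces is a 1-piece. Lemma 2 gives $\sum_{Q\cap F\ne\emptyset}\beta_p^*(Q)^2r(Q)<\infty$.

We use centres of mass, following Lerman's idea as in [BS2]. Let $Z_k$ be a maximal $5r_k$-separated subset of $F$. For $x\in Z_k$, let $v_k(x)$ be the $\mu$-centre of mass of $B(x,r_k)$, so that $|v_k(x)-x|\le r_k$. The sets $V_k=v_k(Z_k)$ converge to $F$. They satisfy the separation and distance hypotheses of Naples' theorem with $C=13$.

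For $x\in Z_k$, let $Q\in\mathcal D_k$ contain $x$. Different $x$ give different $Q$. Choose a line $\ell$ for which the supremum defining $\beta_p^*(Q)^2$ is at most $\beta_p^*(Q)^2+r_k$. If $j\in\{k-1,k\}$ and $|v_j(x')-v_k(x)|\le264\cdot13\,r_k$, then $B(x',r_j)\subset B(z_Q,Ar_k)$. Since $x'\in E_c$, Jensen's inequality gives
$$\operatorname{dist}(v_j(x'),\ell)^2\le r_j^2\,\beta_p(B(x',r_j),\ell)^2\le\frac{4r_k^2}{\min\{c,1\}}\big(\beta_p^*(Q)^2+r_k\big).$$
As in (2), $r_k\#Z_k$ is bounded. Hence the summability hypothesis holds, and $F$ lies on a rectifiable curve.

**(N).** Let $K\subset\Gamma\subset X$ be as in §4. We have $\beta_p^*\le\beta_2^*\le A$. By (3), it suffices to sum $\beta_2^*(Q)^2r(Q)$ over cubes meeting $K$, and negligible families may be ignored.

Apply Lemma 6 with $\varepsilon=1/100$ and $\Lambda=3A$, and fix one class at each level. The balls $B_Q=B(z_Q,Ar_k)$ of level $k$ are then disjoint. Choose $y_Q\in Y_k$ with $|y_Q-w_Q|<r_k$; these points are distinct at each level. A nearest point of $\Gamma$ to any point of $B_Q$ lies in $B(y_Q,3Ar_k)$. By the triangle inequality,
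$$\beta_2^*(Q)^2r_k\le18A^2\beta_\Gamma(y_Q,3Ar_k)^2r_k+2\int_{B_Q}\frac{\operatorname{dist}(y,\Gamma)^2}{r_k^2}\,d\mu(y).$$
The first terms are summable by Schul's theorem. A point $y$ lies in at most one $B_Q$ per level, and only at levels where $\operatorname{dist}(y,\Gamma)\le(A+1)r_k$. So the integrands sum to at most $2(A+1)^2$, and they vanish outside a fixed bounded set. ∎

**Example 7.** Here $J_p^*$ and $J_2^{**}$ are the original dyadic functions of [BS2]. Let $a_j=1/(j\log^2j)$, and define a finite 1-rectifiable measure on $\mathbb R^2$ by
$$\mu=\mathcal H^1\llcorner([0,1]\times\{0\})+\sum_{j\ge2}a_j\,\mathcal H^1\llcorner([0,1]\times\{r_j\}).$$
Let $x\in(0,1)\times\{0\}$. For large $k$, let $Q=I\times[0,r_k)$ be the dyadic square containing $x$. Then $\mu(Q)\asymp\mu(3Q)\asymp r_k$. By scaling and compactness, every line $\ell$ and height $t$ satisfy
$$\int_{3I\times\{t,\,t+r_k\}}\operatorname{dist}(y,\ell)^p\,d\mathcal H^1(y)\gtrsim_pr_k^{p+1}.$$

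Taking $t=0$ gives $\beta_p^*(\mu,Q)^2\gtrsim a_k^{2/p}$. Hence $J_p^*(\mu,x)=\infty$ for every $p>2$. Compare [To] for differently normalized beta numbers.

Next let $Q'=I\times[2r_k,3r_k)$, which is a nearby cube of $Q$. The square $3Q'$ meets only the segments at heights $r_k$ and $2r_k$, whose weights are comparable. Taking $t=r_k$ gives $\beta_2^{**}(\mu,Q)\gtrsim1$, so $J_2^{**}(\mu,x)=\infty$. This also answers, negatively, the question at the end of [BS2, §4].

## 6. Proof of Theorem D

Let $K$ be an $m$-piece contained in a uniformly disconnected set. Then $P_k(x)\subset\overline B(x,\lambda r_k)$, so Proposition 5 gives $M_m<\infty$ almost everywhere on $K$. By inner regularity, only the first assertion of the theorem remains.

Suppose $m=1$ and $M_1(x)<\infty$. Then $r/\mu(B(x,r))\le M_1(x)$ for $r\le1$. Hence $x\in E_c$ and $I_c(x)\le M_1(x)$ for small $c$, and Theorem A applies.

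From now on, $m\ge2$. By restricting to large balls and normalizing, we may assume $\mu(X)=1$.

**Step 1: a tree.** We use radii from the theory of majorizing measures, as in [Be]. For $k\ge1$, put
$$\rho_k(x)=64^{-k}+\inf\{r>0:\mu(B(x,r))\ge8^{-km}\}.$$
These functions are positive, 1-Lipschitz and decreasing in $k$, and $\mu(B(x,\rho_k(x)))\ge8^{-km}$. Writing the infimum as $\int_0^\infty1_{\{\mu(B(x,r))<8^{-km}\}}\,dr$ and summing a geometric series gives
$$\sum_{k\ge1}8^k\rho_k(x)\le1+2\int_0^{\rho_1(x)}\mu(B(x,r))^{-1/m}\,dr.$$
It therefore suffices to prove that $\mu\llcorner F$ is $m$-rectifiable when $F$ is compact, $\mu(F)>0$, and the left side is bounded on $F$. Let $\rho_0$ be a constant exceeding $\operatorname{diam}F$ and $\sup_F\rho_1$. Put $N=\sup_F\sum_{k\ge0}8^k\rho_k$.

At level $k$, say that $v$ *covers* $x$ if $d(x,v)<3\rho_k(x)$. Construct $V_k$ by repeatedly choosing a point that minimizes $\rho_k$ on the compact set of uncovered points of $F$. Distinct chosen points satisfy
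$$d(v,v')\ge3\max\{\rho_k(v),\rho_k(v')\}.$$
Thus the balls $B_v=B(v,\rho_k(v))$ are disjoint, and the process stops. The set $V_0$ is a single point. Moreover,
$$x\in F,\quad v\in V_k,\quad B(x,\rho_k(x))\cap B_v\ne\emptyset\quad\Longrightarrow\quad d(x,v)<3\rho_k(x).\tag{7}$$
Indeed, if a different point $v'\in V_k$ covers $x$, then $3\rho_k(v)\le d(v,v')<\rho_k(v)+4\rho_k(x)$. So $\rho_k(v)<2\rho_k(x)$, which gives (7).

Regard points at different levels as distinct vertices. For $k\ge1$, give each $v\in V_k$ a parent in $V_{k-1}$ that covers it. Let $e(v)<3\rho_{k-1}(v)$ be the distance to that parent.

**Step 2: two estimates.** First,
$$\sum_{k\ge1}8^{k(1-m)}\sum_{v\in V_k}e(v)\le96N.\tag{8}$$
To see this, fix $y\in X$ and a level $j$. Among the vertices $v$ of levels $1,\dots,j$ with $y\in B_v$, if there are any, let $x$ be the deepest. There is at most one such $v$ at each level $k$. By (7), it satisfies $d(x,v)<3\rho_k(x)$, and hence $e(v)\le12\rho_{k-1}(x)$. Therefore
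$$\sum_{k=1}^j\sum_{v\in V_k}8^ke(v)1_{B_v}(y)\le96N.$$
Integration gives (8).

Second, every branch $v_0,v_1,\dots,v_j$ satisfies
$$\sum_{k=1}^j8^ke(v_k)\le42N.\tag{9}$$
Put $x=v_j$ and $D_k=d(x,v_k)$. Then $e(v_k)\le3\rho_{k-1}(x)+3D_k$, so $D_{k-1}\le4D_k+3\rho_{k-1}(x)$. The sum $S=\sum_{k=0}^j8^kD_k$ therefore satisfies $S\le S/2+3N$. The left side of (9) is at most $24N+3S\le42N$.

By (9), taking limits defines a continuous map from the compact space of infinite branches to $F$. It is onto: given $x\in F$, apply a diagonal argument to branches that end at vertices covering $x$. Hence $\mu\llcorner F/\mu(F)$ is the image of a probability measure on the infinite branches.

Let $w(v)$ be the probability of passing through $v$. Since $w^{1-1/m}\le8^{k(1-m)}+8^kw$, estimates (8) and (9) give
$$\sum_{k\ge1}\sum_{v\in V_k}e(v)\big(8^kw(v)+w(v)^{1-1/m}\big)<\infty.\tag{10}$$

**Step 3: reduction to $2^m$-fold branching.** Assign to each vertex a possibly empty interval $T_v\subset[0,1)$, closed on the left and open on the right, of length $w(v)$. Do this so that the intervals of the children partition that of their parent. Each $t\in[0,1)$ determines a branch $(v_j(t))$. The map $u(t)=\lim_jv_j(t)$ sends Lebesgue measure to $\mu\llcorner F/\mu(F)$.

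Let $\Delta_k(t)$ be the $2^m$-adic interval of length $2^{-km}$ containing $t$. Let $j_k(t)$ be the largest $j\le k$ with $\Delta_k(t)\subset T_{v_j(t)}$. Put
$$u_k(t)=v_{j_k(t)}(t),\qquad d_k(t)=d(u_k(t),u_{k+1}(t)).$$
Then $u_k$ is constant on each $\Delta_k(t)$. Discard the countably many endpoints of the intervals $T_v$. For all other $t$, we have $j_k(t)\uparrow\infty$ and $u_k(t)\to u(t)$.

If $j_k(t)<j\le j_{k+1}(t)$, then either $k<j$ or $\operatorname{dist}(t,\partial T_{v_j(t)})\le2^{-km}$. Consequently,
$$G(t):=\sum_{k\ge0}2^kd_k(t)\le\sum_{j\ge1}e(v_j(t))\Big(2^j+\operatorname{dist}(t,\partial T_{v_j(t)})^{-1/m}\Big).$$
Since $m\ge2$, we have $\int_{T_v}\operatorname{dist}(t,\partial T_v)^{-1/m}dt\le4w(v)^{1-1/m}$. By (10), $G$ is integrable.

**Step 4: the Lipschitz maps.** Identify the digits in base $2^m$ with the vectors in $\{-1,1\}^m$. Write $\xi_0(t),\xi_1(t),\dots$ for the digits of $t$. Fix $L>0$. On $\{G\le L\}$, define
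$$s_k(t)=2^{-k}\Big(L-\sum_{i<k}2^id_i(t)\Big)\ge0,\qquad\Phi(t)=\sum_{k\ge0}s_k(t)\xi_k(t)\in[-2L,2L]^m.$$
The number $s_k(t)$ depends only on $\xi_0(t),\dots,\xi_{k-1}(t)$. Interchanging the order of summation gives
$$s_k(t)-\sum_{j>k}s_j(t)=\sum_{i\ge k}d_i(t).$$

Suppose the digits of $t$ and $t'$ first differ at index $k$. Then $u_k(t)=u_k(t')$, and $s_j(t)=s_j(t')$ for $j\le k$. Looking at a coordinate in which $\xi_k(t)$ and $\xi_k(t')$ differ, we get
$$|\Phi(t)-\Phi(t')|\ge\sum_{i\ge k}\big(d_i(t)+d_i(t')\big)\ge d(u(t),u(t')).$$
So $\Phi(t)\mapsto u(t)$ is a well-defined 1-Lipschitz map on a bounded subset of $\mathbb R^m$. Extending it to the closure gives an $m$-piece $K_L\supset u(\{G\le L\})$. Finally,
$$\mu(F\setminus K_L)\le\mu(F)\,|\{G>L\}|\to0\qquad(L\to\infty).$$
This proves Theorem D. ∎

**Sharpness.** Fix $a\ge0$. In $\mathbb R^{m+1}$, form the corner Cantor set whose $j$th generation consists of $2^{j(m+1)}$ cubes of side $2^{-j(m+1)/m}(j+1)^{-a/m}$. It is uniformly disconnected. Its natural measure satisfies $\mu(B(x,r))\asymp r^m\log^a(1/r)$ on the set, for small $r$. By Theorem D, this measure is $m$-rectifiable if $a>m$ and purely $m$-unrectifiable if $a\le m$.
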